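# Error bounds and unequal jump rates in the shape theorem for the spread of an infection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place independent Poisson numbers of healthy particles ($A$-particles), with mean $\mu_A>0$, on the sites of $\mathbb Z^d$, and add a fixed finite nonempty collection of infected particles ($B$-particles). Each particle moves as a continuous time simple random walk, at rate $D_A>0$ or $D_B>0$ according to its current type. An $A$-particle changes to type $B$ as soon as it shares a site with a $B$-particle. Let $\widetilde B(t)$ be the set of sites visited by $B$-particles up to time $t$, and let $B(t)=\widetilde B(t)+[-\frac12,\frac12]^d$. Kesten and Sidoravicius proved that $B(t)/t$ converges to a non-random set $B_0$ when $D_A=D_B$. We strengthen this in two ways. For $D_A=D_B$ and every $d$, we show that $B(t)$ agrees with $tB_0$ up to an error of $\sqrt t$ times a power of $\log t$. For $d=1$ we remove the assumption $D_A=D_B$, and we also obtain a central limit theorem and a law of the iterated logarithm.

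## 1. Introduction

The shape theorem of Kesten and Sidoravicius [KS08] concerns the model of the abstract with $D_A=D_B$. It provides a non-random compact convex set $B_0$, with the origin in its interior, such that for each $\varepsilon>0$, almost surely,
$$
(1-\varepsilon)tB_0\subset B(t)\subset(1+\varepsilon)tB_0\quad\text{for all large }t. \tag{1.1}
$$
The theorem gives no rate of convergence, and its proof depends on a monotonicity which is lost when $D_A\ne D_B$. Our first result supplies a rate in every dimension.

**Theorem 1.** *Let $d\ge1$ and $D_A=D_B$, and put $e(t)=\sqrt t\,(\log t)^{12d+43}$. There is a non-random compact convex set $B_0$, which has the origin as an interior point and is invariant under coordinate reflections and permutations, such that almost surely, for all large $t$,*
$$
\big(t-e(t)\big)B_0\subset B(t)\subset\big(t+e(t)\big)B_0, \tag{1.2}
$$
*and $(t-e(t))B_0$ contains no $A$-particle at time $t$. For every $p$, the probability that one of these assertions fails for some $t\ge s$ is $O(s^{-p})$.*

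Our second result removes the restriction on the rates in dimension one. Write $R_t$ for the position of the rightmost $B$-particle at time $t$.

**Theorem 2.** *Let $d=1$ and let $D_A,D_B>0$ be arbitrary. There are constants $v,\gamma\in(0,\infty)$, depending only on $\mu_A,D_A,D_B$, such that (1.1) holds with $B_0=[-v,v]$. Moreover, $\{(R_{nt}-vnt)/(\gamma\sqrt n)\}_{t\ge0}$ converges in law to standard Brownian motion as $n\to\infty$, and almost surely*
$$
\limsup_{t\to\infty}\frac{R_t-vt}{\sqrt{2t\log\log t}}=\gamma,\qquad
\liminf_{t\to\infty}\frac{R_t-vt}{\sqrt{2t\log\log t}}=-\gamma. \tag{1.3}
$$
*The same limit laws hold with $R_t$ replaced by $\max B(t)$ or by $-\min B(t)$.*

**Remark 1.** By (1.3), the power $\sqrt t$ in Theorem 1 cannot be lowered when $d=1$. We do not claim that it is optimal for $d\ge2$, and we have not tried to optimize the power of the logarithm. The existence of a limit shape when both $d\ge2$ and $D_A\ne D_B$ is not settled here.

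Linear growth of $B(t)$ for equal rates was first proved in [KS05], by a multiscale argument on which [KS08] builds. Dauvergne and Sly [DS] proved linear growth for all positive rates, but not the existence of a speed or a shape. The frog model, in which $D_A=0$, has a shape theorem by [AMP] and [RS], and a one-dimensional central limit theorem by [CQR]. We know of no earlier error bound in (1.1) for $d\ge2$ with both types moving.

The work closest to Theorem 2 is that of Bérard and Ramírez [BR]. They proved the central limit theorem for $d=1$ and $D_A=D_B$, and also treated a modified infection rule with $D_B\ge D_A$. They observed that for the present rule with $D_B>D_A$ their method lacks only a quantitative lower bound on the speed. Their results do not cover $D_B<D_A$.

For Theorem 1 we reveal the particles in the order in which they are infected. If the particles revealed so far are replaced by a new Poisson sample, the system returns to equilibrium. We show that the effect of this replacement can be absorbed by moving the starting time by a power of $\log t$. A martingale inequality then shows that $B(t)$ is close to a non-random set, and these sets are nearly additive in $t$. For Theorem 2 we first obtain a lower bound on the speed from a Lyapunov function, and then construct renewal times. Neither proof uses the results of [KS05], [KS08] or [DS].

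Several ingredients have precedents. Martingale bounds for growth models go back to Kesten [Ke], and filtrations which follow the growing set are used in [ACS] and [C]. Arguments which control the non-random error through approximate additivity and convexity appear in [A], [T], [BIN] and [C]. The conditional Poisson law of the uninfected particles is used in [BR], [S] and [DS], and in [SA], where the depleted population is also compared with a refilled one. Working at a variable scale in dimension one is an idea from [S] and [DS]. Our renewal times are adapted from [BR] and [CQR], and the exponential sum in Section 7 comes from [CQR]. The use of well separated attempts to bound their tails follows [HHSST].

We use the following notation. The $\ell^\infty$-norm is $\|\cdot\|$, the associated Hausdorff distance is $d_H$, and $\mathcal C(r)=[-r,r]^d$. The letters $K,K_1,K_2,\dots$ stand for positive finite constants which may change from line to line, and $K(p)$ may also depend on $p$. A quantity is *negligible* if it is $O(N^{-p})$ for every $p$ as $N\to\infty$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Such bounds will always be uniform in the other parameters, so polynomially many such events may be intersected.

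## 2. Results on Poisson systems of walks

Let $S_t$ be a simple random walk started at $\mathbf 0$, with rate $D_A$ or $D_B$ as the context requires. We use three standard estimates:
$$
P\{\sup_{r\le t}\|S_r\|\ge a\}\le K_1\exp[-K_2a^2/(t+a)], \tag{2.1}
$$
$$
P\{S_t=x\}\le K_1(1+t)^{-1/2},\qquad P\{S_t=x\}\ge K_2t^{-d/2}\ \text{ if }t\ge1,\ \|x\|\le5\sqrt t, \tag{2.2}
$$
and, for $d=1$,
$$
P\{S_t\ge a\}\ge\exp[-Ka^2/t]\quad\text{if }1\le\sqrt t\le a\le t. \tag{2.3}
$$
For (2.3), divide $[0,t]$ into $n=\lceil a^2/t\rceil$ equal parts and require an increment of at least $a/n$ in each.

We extend the paths to negative times. Let $P_x$ be the law of a two-sided rate $D_A$ walk $w:\mathbb R\to\mathbb Z^d$ with $w(0)=x$, and let $\nu=\mu_A\sum_xP_x$. This measure is invariant under shifts of space and time. For every $(x,s)$ we have $\nu\{w(s)=x\}=\mu_A$, and given $w(s)=x$, the forward and backward increments from time $s$ are independent random walks.

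The next statement is the multivariate Mecke formula [LP, Theorem 4.4].

**Theorem A.** *If $\omega$ is a Poisson process with a $\sigma$-finite non-atomic intensity $\nu$, then for measurable $g\ge0$,*
$$
E\sum_{\xi\subset\omega,\,|\xi|=n}g(\xi,\omega\setminus\xi)=\frac1{n!}\int Eg(\{w_1,\dots,w_n\},\omega)\,\nu(dw_1)\cdots\nu(dw_n).
$$

It yields the well known Markov property of stopping sets, in the form which we need.

**Lemma 1.** *Let $H(\omega)$ be a measurably defined set with $\nu(H(\omega))<\infty$ and $\omega\cap H(\omega)$ finite almost surely. Suppose that $H(\omega')=H(\omega)$ for any two configurations with $\omega'\cap H(\omega)=\omega\cap H(\omega)$. Then $H$ is a function of $\omega\cap H$. Given $\omega\cap H$, the process $\omega\setminus H$ is Poisson with intensity $\nu$ restricted to $H^c$.*

*Proof.* By the hypothesis, a finite $\xi\subset\omega$ equals $\omega\cap H(\omega)$ if and only if $\xi\subset H(\xi)$ and $(\omega\setminus\xi)\cap H(\xi)=\emptyset$. In that case $H(\omega)=H(\xi)$. Sum over $\xi$ and apply Theorem A. This shows that, given $\omega\cap H=\xi$, the remaining points form a Poisson process conditioned to avoid $H(\xi)$. ∎

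## 3. A local connection estimate

*In Sections 3–5 we assume $D_A=D_B=D$.* The paths then do not depend on the types, and we identify the particles with the points of a Poisson process $\omega$ of intensity $\nu$. The added $B$-particles are ignored until the end of Section 5.

A space-time point is *occupied* if some particle passes through it. A *chain* from $(x,s)$ to $(y,t)$ consists of times $s=s_0\le\dots\le s_n=t$ and particles $w_1,\dots,w_n$ with
$$
w_1(s)=x,\qquad w_i(s_i)=w_{i+1}(s_i)\ \ (1\le i<n),\qquad w_n(t)=y.
$$
It follows $w_i$ during $[s_{i-1},s_i]$. We write $(x,s)\to(y,t)$ if such a chain exists. Chains are the genealogical paths of [KS05], along which the infection travels.

For a large integer $N$ put
$$
h=\lceil\log N\rceil^3,\qquad L=h^{4d+6},\qquad Q=\mathcal C(N^2)\times[-N^2,N^2].
$$
Note that $\exp[-K\sqrt h]$ is negligible. A path is *tame* if
$$
\|w(t)-w(s)\|\le\big[h\,(h\vee|t-s|)\big]^{1/2}\quad\text{for }|s|,|t|\le3N^2. \tag{3.1}
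$$
We call $\omega$ *good* if it has the following properties.

- **(G1)** Each site of $\mathcal C(N^2)$ is occupied at some moment of each closed interval of length $h$ in $[-N^2,N^2]$.
- **(G2)** If $(x,s)\in Q$, $(x,s)\to(y,t)$ and $t\le s+1$, then $\|y-x\|\le h^2$.
- **(G3)** Every particle which meets $2Q$ is tame.
- **(G4)** If $(x,s),(y,t)\in Q$ are occupied and $t-s\ge L\vee h^2\|y-x\|$, then $(x,s)\to(y,t)$.

Thus we only ask that the infection move at a speed between $h^{-2}$ and $h^2$. This is much easier to prove than linear growth, and it will be enough.

**Lemma 2.** *Let $t_1,\dots,t_n$ be distinct integers and $x_1,\dots,x_n$ sites. If $E_j\subset\{w:w(t_j)=x_j\}$ and $\nu(E_j)\ge a$ for each $j$, then $\nu(\bigcup_jE_j)\ge Ka^2\sqrt n$.*

*Proof.* By (2.2), $\nu(E_i\cap E_j)\le K(1+|t_i-t_j|)^{-1/2}$. The sum of these terms over $i,j$ is at most $Kn^{3/2}$. Apply the Cauchy–Schwarz inequality to the sum of the indicators of the $E_j$. ∎

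**Proposition 3.** *The configuration $\omega$ is good w.o.p.*

*Proof.* **Step 1.** We first check (G1)–(G3). By Lemma 2, a given site is empty at $h$ given consecutive integer times with probability at most $\exp[-K\sqrt h]$. This gives (G1).

By (2.1), the paths which meet $2Q$ and have $w(0)\notin\mathcal C(N^3)$ have negligible measure. By (2.1) and a union bound over intervals with integer endpoints, a walk from a given site is tame w.o.p. This gives (G3).

The number of particles which visit a given site during a time interval of length 2 is Poisson with mean at most $\mu_A(1+2D)$. So w.o.p. no point of $2Q$ carries more than $h$ particles. Consider only jumps out of sites which carry at most $h$ particles. Along a given directed edge these occur at rate at most $Dh/(2d)$. Fix a site $x$ and an integer $r$. The expected number of sequences of $n$ such jumps which form a lattice path from $x$, and occur at increasing times in $[r,r+2]$, is at most $(2Dh)^n/n!$. For $n=h^2$ this is negligible, and (G2) follows.

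**Step 2.** Suppose that (G3) holds, but (G4) fails for two points occupied by $w$ and $\bar w$. Then $w\ne\bar w$. Rounding $s$ up and $t$ down, we obtain integers $s,t\in[-N^2,N^2]$ with
$$
t-s\ge L/2,\qquad\|w(s)-\bar w(t)\|\le2(t-s)/h^2, \tag{3.2}
$$
and with no chain from $(w(s),s)$ to $(\bar w(t),t)$. The set of paths which meet $2Q$ has polynomially bounded measure. By Theorem A we may therefore fix two non-random tame paths $w,\bar w$ which meet $Q$, and integers satisfying (3.2). It suffices to show that w.o.p. the required chain exists in $\omega\cup\{w,\bar w\}$.

Color the particles of $\omega$ red or blue by independent fair coins. Red particles will carry the chain close to $\bar w$, and a blue one will complete it.

Fix a tame path $u$, an integer $r$ with $|r|\le N^2$, and signs $\epsilon_1,\dots,\epsilon_d$. For $1\le j\le h$ let $E_j$ be the set of paths $u'$ with $u'(r+j)=u(r+j)$ and
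$$
h\le\epsilon_i\big[u'(r+h^2)-u(r)\big]_i\le2h\quad\text{for }1\le i\le d.
$$
Since $\|u(r+j)-u(r)\|\le h$, (2.2) gives $\nu(E_j)\ge K$. By Lemma 2, w.o.p. some red particle belongs to $\bigcup_jE_j$.

By Theorem A, w.o.p. this holds simultaneously for all $r$, all signs, and all $u$ which are either $w$ or a tame red particle meeting $2Q$. We assume this, and also that all red particles meeting $2Q$ are tame. Both events concern red particles only.

Choose the signs to point toward a target $y$. One such move takes time $h^2$, and replaces the distance $\delta$ to $y$ in each coordinate by at most $(\delta-h)\vee2h$. So $h^2$ moves, taking time $h^4$, lead from $x$ to within $(\|x-y\|-h^3)\vee2h$ of $y$, provided they all start in $2Q$.

**Step 3.** Let $J=\lfloor(t-s)/h^4\rfloor$. For $0\le j<J$ put $r_j=s+jh^4$ and $y_j=\bar w(r_j+h^2)$. Start at $x_0=w(s)$, steer toward $y_j$ during $[r_{j-1},r_j]$, and let $x_j$ be the position reached. Put $\delta_j=\|x_j-y_j\|$. By (3.1) and (3.2),
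$$
\delta_0\le4Jh^2,\qquad\delta_j\le(\delta_{j-1}+h^{5/2}-h^3)\vee2h.
$$
These bounds keep all the moves starting in $2Q$. They also show that $\delta_j\le2h$ for $J/2\le j<J$. There are at least $L/(5h^4)$ such indices.

Condition on the red particles, which determine the $x_j$. For each of these indices, the paths through both $(x_j,r_j)$ and $(y_j,r_j+h^2)$ have measure at least $Kh^{-d}$, by (2.2). By Lemma 2 the union of these sets has measure at least $Kh^{-2d}(L/h^4)^{1/2}=Kh$. Hence w.o.p. it contains a blue particle, and this particle joins the red chain to $\bar w$ before time $t$. ∎

## 4. A concentration inequality

For a finite nonempty $\Lambda\subset\mathbb Z^d$ and $s\in\mathbb R$, let $\Gamma(\Lambda,s)$ consist of the *source* $\Lambda\times[s,\infty)$ and all points which can be reached from it by a chain. For $t\ge s$ put
$$
U(\Lambda,s;t)=\{y:(y,r)\in\Gamma(\Lambda,s)\text{ for some }r\le t\},
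$$
$$
T(\Lambda,s;z)=\min\{t\ge s:z\in U(\Lambda,s;t)\}.
$$
When $(\Lambda,s)=(\{\mathbf 0\},0)$ we write simply $\Gamma$, $U(t)$ and $T(z)$.

All sets $\Lambda$ below lie in $\mathcal C(N^{3/2})$ and all times lie in $[-N^{3/2},N^{3/2}]$. In a good configuration, (G2) then keeps all relevant points in $Q$. We record three facts about good configurations. First, by (G2),
$$
U(\Lambda,s;t+r)\subset U(\Lambda,s;t)+\mathcal C(h^2\lceil r\rceil). \tag{4.1}
$$
Letting $N\to\infty$, we see in particular that $U(t)$ is almost surely finite. Second,
$$
\begin{gathered}
\text{if }x\in U(\Lambda,s;r)\text{ and }t\ge r+2L+h^2\|y-x\|,\text{ then }y\in U(\Lambda,s;t),\\
\text{and }(y,t)\in\Gamma(\Lambda,s)\text{ if this point is occupied.}
\end{gathered} \tag{4.2}
$$
Indeed, $\Gamma(\Lambda,s)$ contains an occupied point $(x,r')$ with $r'\le r+h$, where we use (G1) if $x\in\Lambda$. By (G4) it contains every occupied $(y,t')$ with $t-h\le t'\le t$, and by (G1) there is such a point. Third, a tame path satisfies
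$$
h^2\|w(t)-w(r)\|\le L+|t-r|/2. \tag{4.3}
$$

The idea of the next proof is that a particle which has once met the infection is soon surrounded by it. From then on the particle is of no use for reaching new sites, and it may be resampled.

**Proposition 4.** *Let $M=2Nh^4$ and $\|z\|\le Nh^2$. Then w.o.p.*
$$
\big|T(z)-E\{T(z)\wedge M\}\big|\le2L\sqrt{Mh}.
$$

*Proof.* We may assume $z\ne\mathbf 0$. By (4.2), in a good configuration
$$
T(\Lambda,s;z)-s\le M\quad\text{whenever }\mathbf 0\in\Lambda. \tag{4.4}
$$
Put $X=T(z)\wedge M$ and
$$
F(\Lambda)=E\{(T(\Lambda,s;z)-s)\wedge M\}.
$$
By stationarity $F$ does not depend on $s$. Also $F(\{\mathbf 0\})=EX$.

**Step 1.** For an integer $j\ge0$ let $H_j$ be the set of paths which meet $\Gamma$ at or before time $j$. Adding or deleting paths outside $H_j$ does not change the chains from the source up to time $j$. Hence Lemma 1 applies to $H_j$. The $\sigma$-fields $\mathcal F_j=\sigma(\omega\cap H_j)$ increase, and $\mathcal F_j$ determines $\Gamma$ up to time $j$.

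Let $\widetilde\omega$ be an independent copy of $\omega$, and put
$$
\omega_j=(\omega\setminus H_j)\cup(\widetilde\omega\cap H_j).
$$
By Lemma 1, $\omega_j$ has the law of $\omega$ and is independent of $\mathcal F_j$. We write $T_j(\Lambda,s;z)$ for hitting times computed in $\omega_j$. The event $\mathcal E_j$ that both $\omega$ and $\omega_j$ are good holds w.o.p.

**Step 2.** Fix $0\le k<M$ and $j\in\{k,k+1\}$. Put $\Lambda=U(k)$ and $\rho(y)=h^2\min_{x\in\Lambda}\|y-x\|$. We claim that on $\mathcal E_j$ every particle $w$ which belongs to only one of $\omega,\omega_j$ satisfies
$$
\rho(w(t))\le4L+(t-k)/2\quad\text{for }k\le t\le N^{3/2}. \tag{4.5}
$$
Such a particle lies in $H_j$. It therefore passes through a point $(x,r)$ with $0\le r\le k+1$ and $x\in U(r)$, and it is tame by (G3).

If $r\ge k$, then $\rho(x)\le h^4$ by (4.1), and (4.5) follows from (4.3). If $r<k$, then by (4.2) the set $\Lambda$ contains all sites within distance $a=\lfloor(k-r-2L)^+/h^2\rfloor$ of $x$. Since $h^2a\ge k-r-3L$, (4.3) gives
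$$
\rho(w(t))\le\big[L+(t-r)/2-(k-r-3L)\big]^+\le4L+(t-k)/2.
$$

**Step 3.** We show that on $\mathcal E_j\cap\{z\notin\Lambda\}$,
$$
T_j(\Lambda,k-6L;z)\le T(z)\le T_j(\Lambda,k+12L;z). \tag{4.6}
$$
For the right hand inequality, take a chain in $\omega_j$ from $\Lambda\times[k+12L,\infty)$ to $(z,t^*)$, where $t^*=T_j(\Lambda,k+12L;z)$. Consider the region
$$
\mathcal K=\{(y,t):t\ge k+2L+\rho(y)\}.
$$
The chain starts in $\mathcal K$. By (4.5), it is also in $\mathcal K$ whenever it follows a particle which is not in $\omega$.

If its last particle is not in $\omega$, then $(z,t^*)\in\mathcal K$, and $z\in U(t^*)$ by (4.2). Otherwise, take the longest final portion of the chain which uses only particles of $\omega$. It starts at a point of $\mathcal K$ which is occupied in $\omega$. This point lies in $\Gamma$ by (4.2), and again $z\in U(t^*)$.

For the left hand inequality, take a chain in $\omega$ from $\{\mathbf 0\}\times[0,\infty)$ to $(z,T(z))$, and keep only its part from time $k$ on. This part starts in $\Lambda\times[k,\infty)$. Repeat the argument with $\omega$ and $\omega_j$ interchanged, and with the region $\{(y,t):t\ge k-4L+\rho(y)\}$. Now (4.2) is applied in $\omega_j$ with $r=s=k-6L$. This proves (4.6).

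**Step 4.** Let $X_j=E\{X\mid\mathcal F_j\}$, so that $X_M=X$. If $z\in U(k)$, then $X_{k+1}=X_k$. On $\{z\notin U(k)\}$, use (4.4), (4.6) and the independence of $\omega_j$ from $\mathcal F_j$. For $j=k,k+1$ they give
$$
|X_j-k-F(U(k))|\le12L+2M\,P\{\mathcal E_j^c\mid\mathcal F_j\}.
$$
By Markov's inequality the last term is at most $L$ w.o.p. Thus w.o.p. $|X_0-EX|\le13L$, and all the differences $\Delta_k=X_{k+1}-X_k$ satisfy $|\Delta_k|\le26L$.

Let $\Delta_k'=\Delta_kI[|\Delta_k|\le26L]$. Since $|\Delta_k|\le M$ and $E\{\Delta_k\mid\mathcal F_k\}=0$,
$$
E\big|E\{\Delta_k'\mid\mathcal F_k\}\big|\le M\,P\{|\Delta_k|>26L\},
$$
which is negligible. So w.o.p. $X-X_0$ is within 1 of $\sum_{k<M}(\Delta_k'-E\{\Delta_k'\mid\mathcal F_k\})$. By Azuma's inequality, this sum exceeds $L\sqrt{Mh}$ in absolute value with probability at most $2e^{-Kh}$. Finally, $X=T(z)$ w.o.p. by (4.4). ∎

For integers $n\ge0$ define the non-random sets
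$$
G(n)=\{z\in\mathbb Z^d:P\{z\in U(n)\}\ge\tfrac12\},
$$
and put $\phi(n)=\sqrt n\,[\log(n+2)]^{12d+36}$. Each $G(n)$ contains $\mathbf 0$.

**Corollary 5.** *Each $G(n)$ is finite, and w.o.p. $d_H(U(n),G(n))\le\phi(N)$ for all $0\le n\le N$.*

*Proof.* By (4.1), $G(n)\subset\mathcal C(Nh^2)$ for $n\le N$ and $N$ large. Let $a=\lceil4L\sqrt{Mh}\rceil$ and $m(z)=E\{T(z)\wedge M\}$. For $\|z\|\le Nh^2$, Proposition 4 shows that $m(z)\le n-a/2$ implies $z\in G(n)$, and that $z\in G(n)$ implies $m(z)\le n+a/2$. Applying the proposition to all these $z$ at once, we get w.o.p.
$$
U((n-a)^+)\subset G(n)\subset U(n+a)\quad\text{for all }n\le N.
$$
Now use (4.1) and $h^2a\le\phi(N)$. ∎

## 5. Proof of the quantitative shape theorem

**Lemma 6.** *For all $m,n\ge0$,*
$$
d_H\big(G(m+n),\,G(m)+G(n)\big)\le K\phi(m+n). \tag{5.1}
$$

*Proof.* We may assume that $N=m+n$ is large. Cutting chains at time $m$ gives
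$$
U(m+n)\subset\bigcup_{x\in U(m)}U(\{x\},m;m+n).
$$
In a good configuration, (4.2) and (4.1) also give
$$
\bigcup_{x\in U(m)}U(\{x\},m+2L;m+2L+n)\subset U(m+n+2L)\subset U(m+n)+\mathcal C(2Lh^2).
$$
Apply Corollary 5 to $\omega$, and to its shifts by $(x,m)$ and $(x,m+2L)$ for all $\|x\|\le Nh^2$. W.o.p. each set in the two unions is within $\phi(N)$ of $x+G(n)$, while $U(m)$ and $U(m+n)$ are within $\phi(N)$ of $G(m)$ and $G(m+n)$. The non-random distance in (5.1) is therefore at most $3\phi(N)+2Lh^2$. ∎

The next lemma uses nothing about the sets $G(n)$ except (5.1). We first treat their convex hulls, and then show that they nearly fill these hulls.

**Lemma 7.** *There is a compact convex set $B_0$ with $d_H(G(n),nB_0)\le K\phi(n)$ for all $n$.*

*Proof.* Let $a_u(n)=\max\{\langle x,u\rangle:x\in G(n)\}$. By (5.1),
$$
|a_u(m+n)-a_u(m)-a_u(n)|\le K\|u\|_1\phi(m+n).
$$
Since $\sum_{j\ge1}2^{-j}\phi(2^jn)\le K\phi(n)$, the limit of $2^{-j}a_u(2^jn)$ exists and is within $K\|u\|_1\phi(n)$ of $a_u(n)$. This limit is additive in $n$, so it equals $n\lambda(u)$ for some $\lambda(u)$.

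As a limit of support functions, $\lambda$ is subadditive and positively homogeneous. It is therefore the support function of a compact convex set $B_0$, and
$$
d_H(\operatorname{conv}G(n),nB_0)\le K\phi(n).
$$

It remains to bound $\delta(n)=d_H(G(n),\operatorname{conv}G(n))$. Let $q=4d^2$, $n\ge q$ and $k=\lfloor n/q\rfloor$. Let $\Sigma$ be the sum of $q$ copies of $G(k)$. Repeated use of (5.1) gives $d_H(G(n),\Sigma)\le K\phi(n)$, and the same bound holds for the convex hulls.

By Carathéodory's theorem, a point of $\operatorname{conv}\Sigma=q\operatorname{conv}G(k)$ has the form $\sum_{i=0}^dc_ig_i$ with $g_i\in G(k)$, $c_i\ge0$ and $\sum c_i=q$. The fractional parts of the $c_i$ add up to an integer $j\le d$. Their contribution to the sum lies in $j\operatorname{conv}G(k)$, and so is within $j\delta(k)$ of $jg$ for some $g\in G(k)$. Since $\sum\lfloor c_i\rfloor g_i+jg\in\Sigma$, we obtain
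$$
\delta(n)\le d\,\delta(k)+K\phi(n).
$$
As $\phi(k)\le\phi(n)/(2d)$, induction gives $\delta(n)\le K_1\phi(n)$. ∎

**Proof of Theorem 1.** The set $B_0$ inherits the symmetries of the $G(n)$. By Corollary 5 and Lemma 7, w.o.p. $\omega$ is good and
$$
d_H\big(U(\{\mathbf 0\},s;s+n),nB_0\big)\le K\phi(N)\quad\text{for }n\le N,\ s\in\{0,L\}. \tag{5.2}
$$
Assume this. By (4.2), $U(N)$ contains all sites of $\mathcal C(N/(2h^2))$. Hence
$$
N\lambda(u)\ge\|u\|_1\big(\lfloor N/(2h^2)\rfloor-K\phi(N)\big).
$$
Taking one large $N$, we conclude that $\mathbf 0$ is an interior point of $B_0$.

Suppose first that $(\mathbf 0,0)$ is occupied in $\omega$, and that exactly the particles there start with type $B$. Let $N-1\le t\le N$. Since $\widetilde B(t)\subset U(N)$, (5.2) gives $B(t)\subset(t+e(t)/2)B_0$.

Next let $y$ be a site within distance $\frac12$ of $(t-e(t)/2)B_0$, and let $n=\lceil t-e(t)/2\rceil$. By (5.2), $y$ is within $K\phi(N)+1$ of $U(\{\mathbf 0\},L;L+n)$. Because $h^2\phi(N)=o(e(t))$, we have
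$$
t\ge L+n+2L+h^2(K\phi(N)+1).
$$
So (4.2) applies to $(y,t)$ with the source $\{\mathbf 0\}\times[L,\infty)$. By (G4), every occupied point of this source up to time $N$ can be reached from $(\mathbf 0,0)$. Hence $y\in\widetilde B(t)$, and all particles at $(y,t)$ have type $B$. This proves all the assertions for $N-1\le t\le N$, with $e(t)/2$ in place of $e(t)$.

Finally, let $k_i\ge1$ particles of type $B$ be added at each of finitely many distinct sites $x_i$. Let $n_i$ denote the number of paths with $w(0)=x_i$. With respect to the law of $\omega$, the enlarged configuration has density
$$
\prod_i\mu_A^{-k_i}\,n_i(n_i-1)\cdots(n_i-k_i+1).
$$
This density is square integrable, so negligible probabilities remain negligible. The infected points are those which can be reached from some $(x_i,0)$, and the preceding conclusion applies around each $x_i$. The remaining half of $e(t)$ absorbs the translations by $x_i$. Summing over $N\ge s$ completes the proof. ∎

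## 6. A lower bound for the speed in dimension one

*From now on $d=1$, and $D_A,D_B>0$ are arbitrary.* We translate so that the rightmost initial $B$-particle is at 0.

A particle now carries a pair $(w,w')$. The paths $w$ form a Poisson process with intensity $\nu$, and the $w'$ are independent rate $D_B$ walks from 0. A particle infected at time $\theta$ has position $w(t\wedge\theta)+w'((t-\theta)^+)$ at time $t$. An added $B$-particle has constant $w$ and $\theta=0$, but we count it as infected before time 0.

Whatever $\theta$ is, a particle stays up to time $N$ in the interval $\{w(r)+w'(r'):0\le r,r'\le N\}$. The number of Poisson particles whose interval contains a given site is Poisson with mean at most $K\sqrt N$. By ergodicity there are sites arbitrarily far out on both sides which lie in no interval. So the infection involves finitely many particles up to time $N$, and the process is well defined.

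Moreover, w.o.p. no site of $[0,N^3]$ holds more than $N$ particles before time $N$. While this is so, and $\max_{s\le t}R_s<N^3$, this maximum increases at rate at most $D_BN$. Hence
$$
\max_{s\le N}R_s<N^3\quad\text{w.o.p.} \tag{6.1}
$$

We consider two processes.

- In the *original process*, the particles with $w(0)\le0$, including the added ones, are called *exceptional*. The others are *regular*. A path is *admissible* if $w(0)\ge1$. We put $R_s=-\infty$ for $s<0$.
- The *fresh process* of slope $\alpha>0$ has one added $B$-particle, at 0. A path is *admissible* if $w(s)\ge\alpha s$ for all $s\le0$, and only Poisson particles with admissible paths are present. All its particles are regular. We put $R_s=\alpha s$ for $s<0$, and write $P^{fr}$ for its law.

The results of this section hold for both. Almost surely no two particles jump together, and the front $R$ moves by unit steps. So a regular Poisson particle is infected at the front, at time
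$$
\theta=\inf\{t\ge0:w(t)\le R_t\}. \tag{6.2}
$$

By a *stopping time* we mean an almost surely finite stopping time $\sigma$ for the natural filtration of $R$. A particle is *old* at $\sigma$ if it is exceptional or was infected strictly before $\sigma$. Otherwise it is *new*. There is always an old $B$-particle at $R_\sigma$, and new particles have $w(\sigma)\ge R_\sigma$. Let $\mathcal G_\sigma$ be generated by $\sigma$ and by the positions and types of the old particles during $(-\infty,\sigma]$. These $\sigma$-fields increase with $\sigma$.

**Lemma 8.** (i) *Given the pairs $(w,w')$ of the old particles, the new ones form a Poisson process. Its intensity is the original one, restricted to admissible paths with $w(s)>R_s$ for $0\le s<\sigma$.*

(ii) *The displacement of an old $B$-particle after $\sigma$ is a rate $D_B$ walk, independent of $\mathcal G_\sigma$ and of the pairs of all other particles.*

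*Proof.* Condition on the exceptional and added particles. Let $H$ be the set of admissible pairs with $w(s)\le R_s$ for some $0\le s<\sigma$. By (6.2), adding or deleting pairs outside $H$ changes neither $R$ on $[0,\sigma]$ nor $\sigma$. So (i) follows from Lemma 1. Part (ii) is the strong Markov property of the walks, since $\sigma$ is also a stopping time for the full system. ∎

When the front has been slow, few $A$-particles remain just ahead of it. We measure the width of this depleted zone by
$$
W_t=\sup_{s\le t}\,[R_s+f(t-s)]-R_t,\qquad f(r)=\sqrt r\,[\log(e+r)]^{1/8}.
$$
The function $f$ is increasing, and it is subadditive because $f(r)/r$ decreases. Beyond a zone of width $\ell$ there are of order $\ell$ particles within distance $\ell$. The fastest of them carry the front across the zone in a time much shorter than $\ell^2$, and this makes the zone narrower.

**Proposition 9.** *There is a $v_0>0$, depending only on $\mu_A,D_A,D_B$, such that for all $a,p>0$, $x\ge1$ and all stopping times $\sigma$, on $\{W_\sigma\le a\}$,*
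$$
P\{R_{\sigma+r}-R_\sigma\le v_0r-x\text{ for some }r\ge0\mid\mathcal G_\sigma\}\le K(a,p)\,x^{-p}.
$$

*Proof.* **Step 1.** Condition on $\mathcal G_\sigma$, and let $\ell\ge W_\sigma$ be a large integer. Put $\Delta=\ell^2/\sqrt{\log\ell}$. Let $\sigma'$ be the earlier of $\sigma+\Delta$ and the first time after $\sigma$ at which $R=R_\sigma+\ell$. We speak of *success* if $R_{\sigma'}=R_\sigma+\ell$. We show that the probability of success tends to 1 as $\ell\to\infty$, uniformly in the conditioning.

Choose an old $B$-particle at $R_\sigma$, and let $b$ be its largest displacement to the left during $[\sigma,\sigma+\Delta]$. Then $R\ge R_\sigma-b$ on this interval, and
$$
E\{b^p\mid\mathcal G_\sigma\}\le K(p)\Delta^{p/2}=o(\ell^p). \tag{6.3}
$$

By the law of the iterated logarithm, for large $\ell$ a rate $D_A$ walk satisfies $S_r>-\ell-f(r)$ for all $r\ge0$ with probability at least $\frac12$. Suppose $w(\sigma)\ge R_\sigma+2\ell$, and the backward increments of $w$ from $\sigma$ satisfy this bound. Then for all $s\le\sigma$,
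$$
w(s)>R_\sigma+W_\sigma-f(\sigma-s)\ge R_s.
$$
In particular $w$ is admissible. By Lemma 8, the new particles therefore have intensity at least $\mu_A/2$ at each site of $R_\sigma+[2\ell,3\ell]$.

Call such a particle a *runner* if
$$
w(\sigma+\Delta/2)-w(\sigma)\le-4\ell\quad\text{and}\quad w'(\Delta/2)\ge2\ell.
$$
By (2.3), the number of runners is Poisson with mean at least $\frac12\mu_A\ell\exp[-K\sqrt{\log\ell}\,]$, which tends to infinity. If $b\le\ell$, a runner is infected by time $\sigma+\Delta/2$, at a site not to the left of $R_\sigma-\ell$. A time $\Delta/2$ later it is at or beyond $R_\sigma+\ell$. Together with (6.3), this proves the claim.

**Step 2.** We have $R\le R_\sigma+\ell$ on $[\sigma,\sigma']$. Hence, by subadditivity of $f$,
$$
W_{\sigma'}\le\ell-(R_{\sigma'}-R_\sigma)+f(\Delta)\le f(\Delta)+(\ell+b)I[\text{no success}].
$$
Now $f(\Delta)\le K\ell(\log\ell)^{-1/8}$. So Step 1 and (6.3) give, for every $p$,
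$$
E\{(W_{\sigma'}+1)^p\mid\mathcal G_\sigma\}=o(\ell^p). \tag{6.4}
$$
They also allow us to fix an integer $\ell_*\ge3$ such that $E\{R_{\sigma'}-R_\sigma\mid\mathcal G_\sigma\}\ge2$ whenever $\ell\ge\ell_*$.

Put $t_0=\sigma$ and $\ell_n=\lceil W_{t_n}\rceil\vee\ell_*$. Let $t_{n+1}$ and $b_n$ be the variables $\sigma'$ and $b$ obtained from $t_n$ and $\ell_n$. Each step either lasts at least one unit of time or contains a jump of $R$, so $t_n\to\infty$. By (6.4),
$$
E\{\ell_{n+1}^p\mid\mathcal G_{t_n}\}\le\tfrac12\ell_n^p+c_p, \tag{6.5}
$$
where $c_p$ depends only on $p,\mu_A,D_A,D_B$. Thus, on $\{W_\sigma\le a\}$ and given $\mathcal G_\sigma$, each moment of $\ell_n$ and of $b_n$ is bounded uniformly in $n$.

**Step 3.** Take $v_0=1/(2c_2)$ and
$$
V_n=R_{t_n}-R_\sigma-v_0(t_n-\sigma)-2v_0\ell_n^2.
$$
Since $t_{n+1}-t_n\le\ell_n^2$, (6.5) gives
$$
E\{V_{n+1}-V_n\mid\mathcal G_{t_n}\}\ge2-v_0\ell_n^2+2v_0(\tfrac12\ell_n^2-c_2)=1.
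$$
So $V_n\ge V_0+n+M_n$ for a martingale $M_n$ with $M_0=0$. Its increments have uniformly bounded moments of each order, because $|R_{t_{n+1}}-R_{t_n}|\le\ell_n+b_n$. Burkholder's inequality gives $E\{|M_n|^p\mid\mathcal G_\sigma\}\le K(a,p)n^{p/2}$ for $p\ge2$.

For $t_n\le t\le t_{n+1}$,
$$
R_t-R_\sigma-v_0(t-\sigma)\ge V_n-b_n\ge n+M_n-b_n-2v_0\ell_0^2.
$$
For large $x$ and $p>2$, the probability in the proposition is therefore at most
$$
K(a,p)\sum_{n\ge0}(n+1)^{p/2}(n+x)^{-p}\le K(a,p)\,x^{1-p/2}.
$$
Since $p$ is arbitrary, this completes the proof. ∎

## 7. From record times to renewal times

Fix the slope $\alpha=v_0/2$. We call $x-\alpha t$ the *height* of $(x,t)$, and put $Y_t=R_t-\alpha t$. A time $t>0$ is a *record time* if $Y_t>Y_s$ for all $0\le s<t$. At such a time one $B$-particle, the *leader*, jumps to the right, and all other old particles have height at most $Y_t-1$.

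For integers $y\ge0$ let $\sigma_y$ be the first time $t\ge0$ with $Y_t\ge y$. Then $y\le Y_{\sigma_y}<y+1$, and $\sigma_y$ is a record time for $y\ge1$. At time 0 and at record times, $W\le\sup_r[f(r)-\alpha r]<\infty$. So by Proposition 9 all $\sigma_y$ are finite, and for $x\ge1$,
$$
P\{\sigma_{y+1}-\sigma_y>x\mid\mathcal G_{\sigma_y}\}+P\{Y_s\le y-x\text{ for some }s\ge\sigma_y\mid\mathcal G_{\sigma_y}\}\le K(p)x^{-p}. \tag{7.1}
$$

Choose $\beta>0$ with $(D_A\vee D_B)(\cosh\beta-1)\le\alpha\beta/2$. For either rate, $\exp[\beta(S_r-\alpha r/2)]$ is a supermartingale. Hence
$$
P\{S_r-\alpha r\ge x\text{ for some }r\ge m\}\le e^{-\beta x-\alpha\beta m/2}. \tag{7.2}
$$
Let $Z$ be the supremum, over the exceptional particles, of
$$
\sup_{r\ge0}[w(r)-\alpha r]+\sup_{r\ge0}[w'(r)-\alpha r].
$$
In the fresh process $Z=-\infty$. No exceptional particle has height above $Z$ at any time $t\ge0$, and (7.2) gives $P\{Z>x\}\le Ke^{-\beta x/2}$.

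A particle which is new at a record time $t$ is *clean* if $w(s)-\alpha s\ge Y_t$ for all $s\le t$. A record time $t$ is a *renewal time* if the following hold.

- **(R1)** $Y_s>Y_t-\frac12$ for all $s\ge t$.
- **(R2)** Every new particle is clean.
- **(R3)** Every regular old particle other than the leader has height at most $Y_t-\frac12$ at all times $s\ge t$.
- **(R4)** $Z\le Y_t-\frac12$.

The *restarted process* at $t$ is the process formed by the leader and the clean particles alone, with $(R_t,t)$ as origin. Let $\mathcal D$ be the event that $Y_s>-\frac12$ for all $s\ge0$.

For a stopping time $\sigma$ which is a record time, let $\mathcal O_\sigma$ be generated by $\mathcal G_\sigma$ and by the pairs of all particles other than the leader and the clean ones.

**Lemma 10.** *The restarted process at $\sigma$ has law $P^{fr}$ and is independent of $\mathcal O_\sigma$. The events (R2)–(R4) belong to $\mathcal O_\sigma$. When they occur, (R1) holds if and only if the restarted process is in $\mathcal D$, and in that case the two fronts coincide from time $\sigma$ on. Finally, $P^{fr}\{\mathcal D\}>0$.*

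*Proof.* Since $\sigma$ is a record time, a path of height at least $Y_\sigma$ throughout $(-\infty,\sigma]$ is admissible and satisfies $w(s)>R_s$ on $[0,\sigma)$. The first assertion now follows from Lemma 8 and the invariance of $\nu$. The second is clear, once we note that (R4) fails if the leader is exceptional.

Under (R2)–(R4), every particle outside the restarted process has height at most $Y_\sigma-\frac12$ from time $\sigma$ on. By (6.2), the front alone determines when the clean particles are infected. By induction over the jumps, the two fronts coincide until one of them has height at most $Y_\sigma-\frac12$, and at that moment so does the other. This proves the third assertion.

In the fresh process, with positive probability the initial particle makes $y+1$ steps to the right and none to the left by time $1/(3\alpha)$. Then $Y>-\frac12$ on $[0,\sigma_y]$. For large $y$, (7.1) shows that $Y$ stays positive after $\sigma_y$ with conditional probability at least $\frac12$, given $\mathcal G_{\sigma_y}$. Hence $P^{fr}\{\mathcal D\}>0$. ∎

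The next two results concern the original process. Condition (R3) is unlikely if many old particles are near the front. To control their number, define
$$
\Phi_y=\sum\exp\big[\beta(\text{height at time }\sigma_y-y)\big],
$$
where the sum is over the regular particles which are old at $\sigma_y$. Note that $\Phi_0=0$. Let $\mathcal A_y$ be the event that (R2) and (R3) hold at $\sigma_y$ and the restarted process is in $\mathcal D$.

**Lemma 11.** *We have*
$$
P\{\mathcal A_y\mid\mathcal G_{\sigma_y}\}\ge K_1e^{-K_2\Phi_y}\quad(y\ge1), \tag{7.3}
$$
$$
E\{\Phi_{y+m}\mid\mathcal G_{\sigma_y}\}\le e^{-\beta m}\Phi_y+K_3\quad(y,m\ge0). \tag{7.4}
$$

*Proof.* Condition on $\mathcal G_{\sigma_y}$. By Lemma 8 the three requirements in $\mathcal A_y$ are independent. The last has probability $P^{fr}\{\mathcal D\}$. By (7.2) for the backward increments, the number of new particles which are not clean is Poisson with mean at most $\mu_A\sum_{x\ge0}e^{-\beta x}$. So (R2) has probability bounded away from 0.

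A regular old particle of height $g$, other than the leader, violates (R3) with probability at most $\exp[\beta(g-Y_{\sigma_y}+\frac12)]$. Each of these bounds is at most $e^{-\beta/2}$, and their sum is at most $e^{\beta/2}\Phi_y$. By independence, (R3) has probability at least $e^{-K_2\Phi_y}$. This proves (7.3).

For a $B$-particle, $\exp[\beta\cdot\text{height}]$ is a supermartingale from its infection time on. Let $n_y$ be the number of regular particles infected during $[\sigma_y,\sigma_{y+1})$. Each is infected at a height below $y+1$. Optional stopping therefore gives
$$
E\{\Phi_{y+1}\mid\mathcal G_{\sigma_y}\}\le e^{-\beta}\Phi_y+E\{n_y\mid\mathcal G_{\sigma_y}\}.
$$
On $\{k-1<\sigma_{y+1}-\sigma_y\le k\}$, $n_y$ is at most the number of new particles whose path $w$ enters $(-\infty,R_{\sigma_y}+1+\alpha k]$ during $[\sigma_y,\sigma_y+k]$. This number is conditionally Poisson with mean at most $Kk$. By the Cauchy–Schwarz inequality and (7.1) with $p=6$,
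$$
E\{n_y\mid\mathcal G_{\sigma_y}\}\le K\sum_{k\ge1}k\cdot k^{-3}.
$$
Iteration gives (7.4). ∎

Let $\tau_1<\tau_2<\cdots$ be the renewal times, with $\tau_k=\infty$ if there are fewer than $k$.

**Proposition 12.** *In the original process, $\tau_2$ and $R_{\tau_2}$ have finite moments of all orders.*

*Proof.* By (6.1) it suffices to show that $\tau_2\le N$ w.o.p. We make many attempts at a renewal, and watch each one long enough that a later failure is very unlikely.

**Step 1.** Let $m=\lfloor N^{1/4}\rfloor$ and $y_0'=s_0'=0$. For $1\le j\le2m$ define
$$
y_j=y_{j-1}'+m,\quad s_j=\sigma_{y_j},\quad y_j'=\min\{y\ge y_j+m:\sigma_y\ge s_j+m\},\quad s_j'=\sigma_{y_j'}.
$$
By (7.4), $E\Phi_y\le K_3$. Together with (6.1) and (7.1), this shows that w.o.p. $Z\le m-1$, $\max_{s\le N}R_s<N^3$, and for all $y\le N^3$,
$$
\sigma_{y+1}-\sigma_y\le m,\qquad\Phi_y\le e^{\sqrt m},\qquad Y_s>y-m/2\ \text{ for }s\ge\sigma_y. \tag{7.5}
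$$
On this event (7.5) applies to every $y$ with $\sigma_y\le N$. By induction $s_j'-s_{j-1}'\le2m^2$, and so $s_{2m}'\le4m^3\le N$.

**Step 2.** Let $\mathcal J_j$ be the following event: for $t=s_j$, (R1) and (R3) hold up to time $s_j'$, and every particle which is new at $s_j$ and old at $s_j'$ is clean at $s_j$. This event belongs to $\mathcal H_j=\mathcal G_{s_j'}$. It occurs if $s_j$ is a renewal time, and hence on $\mathcal A_{y_j}\cap\{Z\le m-1\}$.

On $\{\Phi_{y_{j-1}'}\le e^{\sqrt m}\}$, (7.4) gives $E\{\Phi_{y_j}\mid\mathcal H_{j-1}\}\le K$. By (7.3) and Jensen's inequality there is a constant $\delta\in(0,1)$ such that $P\{\mathcal J_j\mid\mathcal H_{j-1}\}\ge\delta-\varepsilon_j$, where
$$
\varepsilon_j=I[\Phi_{y_{j-1}'}>e^{\sqrt m}]+P\{Z>m-1\mid\mathcal H_{j-1}\}.
$$
By Step 1, $E\varepsilon_j$ is negligible. The probability that none of $\mathcal J_1,\dots,\mathcal J_m$ occurs is at most $(1-\delta)^m+\sum_jE\varepsilon_j$, which is negligible. The same holds for $\mathcal J_{m+1},\dots,\mathcal J_{2m}$.

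**Step 3.** It remains to show that w.o.p. $s_j$ is a renewal time whenever $\mathcal J_j$ occurs. On the event of Step 1, (R4) holds, and (R1) cannot fail after $s_j'$.

By (7.2), the probability given $\mathcal G_{s_j}$ that (R3) is violated after time $s_j+m$ is at most $e^{\beta/2-\alpha\beta m/2}\Phi_{y_j}$. This is negligible when $\Phi_{y_j}\le e^{\sqrt m}$.

Finally, if $\mathcal J_j$ occurs and (R2) fails, then some particle which is not clean at $s_j$ is still new at $s_j'$. Its path $w$ has height below $Y_{s_j}$ at some time before $s_j$, and height at least $Y_{s_j}+m-1$ at time $s_j'$. By Lemma 8 and (7.2), the expected number of such paths is at most
$$
\mu_A\sum_{x\ge0}e^{-\beta x}\big(1\wedge e^{-\beta(m-1-x)}\big),
$$
which is negligible. ∎

## 8. Proof of the one-dimensional shape theorem

**Lemma 13.** *In the original process all $\tau_k$ are almost surely finite. The pairs $(\tau_{k+1}-\tau_k,R_{\tau_{k+1}}-R_{\tau_k})$, $k\ge1$, are i.i.d., with the law of $(\tau_1,R_{\tau_1})$ under $P^{fr}\{\cdot\mid\mathcal D\}$.*

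*Proof.* In either process let $\pi_n$ be the $n$-th record time, and suppose that it is a renewal time. For $k<n$, whether $\pi_k$ is a renewal time is then decided by $\mathcal O_{\pi_n}$, for the following reasons.

- Condition (R1) at $\pi_k$ need only be checked up to time $\pi_n$.
- Condition (R2) need only be checked for particles which are old at $\pi_n$. The others are clean at $\pi_n$, and hence at $\pi_k$.
- Condition (R3) involves only particles which are old at $\pi_n$. If it involves the leader at $\pi_n$, it is already violated at time $\pi_n$.
- Condition (R4) does not involve the leader at $\pi_n$, which is regular.

In the fresh process, $\mathcal D$ is likewise decided by $Y$ on $[0,\pi_n]$.

By Lemma 10, $\{\tau_1=\pi_n\}$ is thus the intersection of an event of $\mathcal O_{\pi_n}$ with the event that the restarted process at $\pi_n$ is in $\mathcal D$. In the fresh process the same is true of $\mathcal D\cap\{\tau_1=\pi_n\}$. Now sum over $n$. Given $\tau_1<\infty$, the restarted process at $\tau_1$ has law $P^{fr}\{\cdot\mid\mathcal D\}$ and is independent of $(\tau_1,R_{\tau_1})$. This holds both in the original process and under $P^{fr}\{\cdot\mid\mathcal D\}$.

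The renewal times after $\tau_1$ are exactly those of the restarted process. Indeed, the two processes have the same front and the same new particles after $\tau_1$. The discarded particles stay at height at most $Y_{\tau_1}-\frac12$, and $Z\le Y_{\tau_1}-\frac12$, so they cannot cause (R3) or (R4) to fail at a later record time.

In particular, Proposition 12 implies $\tau_1<\infty$ almost surely under $P^{fr}\{\cdot\mid\mathcal D\}$. The lemma follows by induction. ∎

**Proof of Theorem 2.** Let $(\tau,\chi)$ have the common law of the pairs in Lemma 13. This law depends only on $\mu_A,D_A,D_B$. Both variables are positive, and by Proposition 12 they have all moments. Put
$$
v=\frac{E\chi}{E\tau},\qquad\gamma^2=\frac{E(\chi-v\tau)^2}{E\tau}.
$$
If $\gamma$ were 0, then $\tau$ would take its values in the countable set $v^{-1}\mathbb Z$. This is impossible, because $\tau$ is a jump time in the fresh process, and almost surely no particle jumps at a given time. So $\gamma>0$.

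For $t\ge\tau_1$ define $k=k(t)$ by $\tau_k\le t<\tau_{k+1}$. Then $k(t)/t\to1/E\tau$ almost surely. By (R1) at $\tau_k$ and the record property of $\tau_{k+1}$,
$$
R_{\tau_k}\le R_t\le\max_{s\le t}R_s\le R_{\tau_{k+1}}.
$$
By the Borel–Cantelli lemma, both entries of the $k$-th pair in Lemma 13 are almost surely $O(k^{1/4})$. Hence, almost surely,
$$
R_t-vt=\sum_{1\le i<k(t)}\big[R_{\tau_{i+1}}-R_{\tau_i}-v(\tau_{i+1}-\tau_i)\big]+O(t^{1/4}),
$$
and the same holds for $\max B(t)=\max_{s\le t}R_s+\frac12$. The summands are i.i.d., with mean 0 and variance $\gamma^2E\tau$. Donsker's theorem, with the time change $k(t)$, gives the convergence to Brownian motion. The Hartman–Wintner theorem gives (1.3).

Since $v$ and $\gamma$ do not depend on the initial $B$-particles, reflection gives the same results for $-\min B(t)$.

Finally, $\widetilde B(t)$ is a union of lattice intervals, each of which contains the site of an initial $B$-particle. By recurrence, any one initial $B$-particle eventually visits all these sites. From then on $B(t)$ is an interval, and (1.1) follows with $B_0=[-v,v]$. ∎

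## References

[A] K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997), 30–55.

[AMP] O. S. M. Alves, F. P. Machado and S. Yu. Popov, The shape theorem for the frog model, *Ann. Appl. Probab.* 12 (2002), 533–546.

[ACS] S. N. Armstrong, P. Cardaliaguet and P. E. Souganidis, Error estimates and convergence rates for the stochastic homogenization of Hamilton–Jacobi equations, *J. Amer. Math. Soc.* 27 (2014), 479–540.

[BR] J. Bérard and A. F. Ramírez, Fluctuations of the front in a one-dimensional model for the spread of an infection, *Ann. Probab.* 44 (2016), 2770–2816.

[BIN] D. Burago, S. Ivanov and A. Novikov, Feeble fish in time-dependent waters and homogenization of the G-equation, *Comm. Pure Appl. Math.* 73 (2020), 1453–1489.

[CQR] F. Comets, J. Quastel and A. F. Ramírez, Fluctuations of the front in a one dimensional model of $X+Y\to2X$, *Trans. Amer. Math. Soc.* 361 (2009), 6165–6189.

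[C] W. Cooperman, Quantitative stochastic homogenization of the G equation, arXiv:2111.05221.

[DS] D. Dauvergne and A. Sly, Spread of infections in a heterogeneous moving population, arXiv:2105.11947.

[HHSST] M. R. Hilário, F. den Hollander, R. S. dos Santos, V. Sidoravicius and A. Teixeira, Random walk on random walks, *Electron. J. Probab.* 20 (2015), no. 95.

[Ke] H. Kesten, On the speed of convergence in first-passage percolation, *Ann. Appl. Probab.* 3 (1993), 296–338.

[KS05] H. Kesten and V. Sidoravicius, The spread of a rumor or infection in a moving population, *Ann. Probab.* 33 (2005), 2402–2462.

[KS08] H. Kesten and V. Sidoravicius, A shape theorem for the spread of an infection, *Ann. of Math.* 167 (2008), 701–766; arXiv:math/0312511.

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[RS] A. F. Ramírez and V. Sidoravicius, Asymptotic behavior of a stochastic combustion growth process, *J. Eur. Math. Soc.* 6 (2004), 293–334.

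[SA] A. Sepehri and M. Afshar, History laws, susceptible depletion, and comparison principles in Brownian SIR epidemics, arXiv:2612.11572.

[S] A. Sly, On one-dimensional multi-particle diffusion limited aggregation, in *In and Out of Equilibrium 3: Celebrating Vladas Sidoravicius*, Birkhäuser, 2021, 755–774.

[T] R. Tessera, Speed of convergence in first passage percolation and geodesicity of the average distance, *Ann. Inst. Henri Poincaré Probab. Stat.* 54 (2018), 569–586.
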